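\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemm}[Thm]{Lemma}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\dm}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hf}{H_{\mathrm{f}}}
\newcommand{\Pf}{P_{\mathrm{f}}}
\newcommand{\hy}{\mathrm{hy}}
\newcommand{\hco}{h_{\mathrm{co}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1} (#2).}
\newcommand{\pf}{\par\noindent\textbf{Proof}: }
\newcommand{\eop}{\hfill$\Box$\par\medskip}

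\title{\textsf{Corrections to the Retarded van der Waals Potential,
Uniformly in the Distance}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the interaction energy of two hydrogen atoms in non-relativistic QED through relative order $\alpha^2$. The relative error is $\cO(\alpha^3\log\alpha^{-1}+(\alpha R)^{-3})$, uniformly for all distances $R$ beyond a fixed multiple of the Bohr radius. On the crossover scale $R\sim\alpha^{-2}$ this gives the energy up to $\cO(\alpha^{11}\log\alpha^{-1})$, the leading term being of order $\alpha^8$. We also prove the resolvent convergence conjectured by Miyao and Spohn, in norm and with rate $\alpha$.
\end{abstract}

\section{Introduction}

Two neutral atoms at distance $R$ attract each other. With Coulomb forces alone the interaction energy decays as $-R^{-6}$ \cite{MoSi,LT,AS}. Casimir and Polder \cite{CP} found in fourth order perturbation theory that the radiation field turns this into $-R^{-7}$. On the same perturbative level their formula has been supplemented by magnetic terms \cite{FS}, higher multipoles \cite{MiSu,MBD}, and relativistic corrections \cite{Pa}.

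Miyao and Spohn \cite{MS2} made this into a limit problem for the ground state energy $E_\alpha(R)$ of the Pauli--Fierz hamiltonian, with $\alpha$ the fine structure constant. They consider distances $\alpha^{-\gamma}R$ as $\alpha\to0$. Their prediction is the $R^{-6}$ law for $1<\gamma<2$, the $R^{-7}$ law for $\gamma>2$, and an interaction energy $-\alpha^8\hco(R)$ at $\gamma=2$, with $\hco$ explicit. Proposition 3.1 of \cite{MS2} proves the corresponding limits for one term in the second cumulant of the functional integral of \cite{MS1}. The higher cumulants are dropped there, and the atom coupled to the field is replaced by a Schr\"odinger atom. The scales $\gamma\le1$ are reduced to a conjecture on resolvent convergence. Within the dipole approximation, Koppen \cite{Ko} analysed coefficients of the perturbation series, and Miyao \cite{Mi} proved the $R^{-7}$ law for harmonically bound electrons. For a single atom the binding energy is known up to the order $\alpha^5\log\alpha^{-1}$ of the Lamb shift \cite{HS,BCVV}.

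Our subject is the interaction energy beyond leading order. We obtain it up to terms of the relative size of the Lamb shift, uniformly in the distance, without dipole approximation or infrared cutoff. Mass renormalization and the size of the charges change $\hco$ into a function $h_*$. All other effects of relative order $\alpha^2$ are collected in an explicit function $h_2$, which does not depend on the ultraviolet cutoff. At $\gamma=2$ the result reads
\[
E_\alpha(\alpha^{-2}R)-2E_{1,\alpha}=-\alpha^8h_*(R)-\alpha^{10}h_2(R)+\cO(\alpha^{11}\log\alpha^{-1}),
\]
where $E_{1,\alpha}$ is the energy of one atom. As in \cite{MS1} we subtract $2E_{1,\alpha}$ inside a functional integral. We keep the time interval finite, however. It is long enough to single out the ground state, and short enough for the interaction of the atoms to remain a small random variable.

The results are stated in Section 2. Section 3 proves the conjecture of \cite{MS2}. Sections 4 and 5 contain an infrared estimate and the response functions of one atom. In Section 6 we compute the interaction energy.

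\section{Hamiltonians and main results}

We use the model of \cite{MS2}, with $\hbar$, the speed of light and the bare mass equal to $1$. The nuclei are fixed. The electrons are spinless and no permutation symmetry is imposed. All charges are smeared by a real, radial function $\varphi\in L^2(\mathbb R^3)$ of compact support with $\int\varphi=1$, so that $\hat\varphi(0)=(2\pi)^{-3/2}$.

We measure lengths in units of $\alpha^{-1}$, and energies and photon momenta in units of $\alpha^2$. The nuclei are then at $r_1=0$ and $r_2=r=(0,0,L)$ with $L=\alpha R$. The photon variable $k$ includes the polarization index, and $\varepsilon(k)\perp k$ is the polarization vector. On the Fock space $\mathfrak F$ with vacuum $\Omega$ let
\begin{gather*}
\Hf=\int\dm k\,|k|\,a(k)^*a(k),\qquad \Pf=\alpha\int\dm k\,k\,a(k)^*a(k),\\
A^+(x)=\int\dm k\,g_k(x)a(k)^*,\qquad
g_k(x)=\sqrt{2\pi}\,\alpha^{3/2}\hat\varphi(\alpha^2k)|k|^{-1/2}\varepsilon(k)\ex^{-\im\alpha k\cdot x},
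\end{gather*}
and $A^-=(A^+)^*$, $A=A^++A^-$, $g_k=g_k(0)$. For $n=1,2$ we define on $L^2(\mathbb R^{3n})\otimes\mathfrak F$
\[
v_j=p_j-A(x_j+r_j),\qquad T_n=\sum_{j=1}^n\tfrac12:\!v_j^2\!:+\Hf,\qquad H_n=T_n-\sum_{j=1}^nV_\alpha(x_j).
\]
Here $V_\alpha=\varphi_\alpha*\varphi_\alpha*|x|^{-1}$ with $\varphi_\alpha(x)=\alpha^{-3}\varphi(x/\alpha)$. The Coulomb interaction of the atoms is
\[
V_{\alpha,L}=V_\alpha(r)-V_\alpha(r-x_1)-V_\alpha(r+x_2)+V_\alpha(r+x_2-x_1).
\]
In the original units the ground state energies are
\[
E_{1,\alpha}=\alpha^2\inf\mathrm{spec}\,H_1,\qquad E_\alpha(R)=\alpha^2\inf\mathrm{spec}\,(H_2+V_{\alpha,L}).
\]
Throughout, $\alpha$ is small, and $c,C$ are positive constants which depend only on $\varphi$ unless stated otherwise. By Newton's theorem
\begin{equation}\label{Newton}
\big|V_\alpha(x)-|x|^{-1}\big|\le C|x|^{-1}\one(|x|\le C\alpha).
\end{equation}
This difference is $\cO(\alpha)$ as a form on $H^1$, by Hardy's inequality, and $\cO(\alpha^2)$ as a form on $H^2(\mathbb R^3)$.

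\subsection{The scale $0\le\gamma\le1$}

Let $T^0=\frac12\sum_jp_j^2+\Hf$ and
\begin{equation}\label{a0}
a_0=\frac12\int\dm k_1\dm k_2\,\frac{|g_{k_1}\cdot g_{k_2}|^2}{|k_1|+|k_2|+\frac12\alpha^2|k_1+k_2|^2}.
\end{equation}
By scaling, $a_0$ does not depend on $\alpha$.

\begin{Thm}\label{ThmRes}
Let $n=1,2$ and let $W$ be a real potential with $\|Wu\|\le C_0\|u\|_{H^1}$. There are $z$ and $C$, depending only on $\varphi$ and $C_0$, such that for small $\alpha$
\[
\big\|(T_n+W+z)^{-1}-(T^0+W-na_0+z)^{-1}\big\|\le C\alpha .
\]
\end{Thm}

Conjecture 2.1 of \cite{MS2} asserts strong convergence for $W=0$. The theorem covers the Coulomb potentials uniformly in $L$. Thus, if $E_{\rm el}(L)$ is the ground state energy of the Schr\"odinger hydrogen molecule without nuclear repulsion, then uniformly in $R\ge0$
\[
E_\alpha(R)=\alpha^2\big(V_\alpha(r)+E_{\rm el}(\alpha R)-2a_0\big)+\cO(\alpha^3).
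\]

\subsection{The scale $\gamma>1$}

We first define the renormalized mass. Let $\mathfrak F_>$ be the Fock space of the photons with $|k|>1$, and $A_>$ the corresponding part of $A(0)$. On $\mathfrak F_>$ put
\[
Q=\Pf+A_>,\qquad T_>(P)=\tfrac12:\!(P-Q)^2\!:+\Hf,\qquad P\in\mathbb R^3.
\]
We show in Section 5 that $T_>(0)$ has a simple, isolated lowest eigenvalue $E_>$, with normalized eigenvector $\eta$. The mass $m$ is given by the curvature of this eigenvalue in $P$,
\begin{equation}\label{mass}
m^{-1}=1-\tfrac23\sum_{i=1}^3\la Q_i\eta,\zeta_i\ra,\qquad \zeta_i=(T_>(0)-E_>)^{-1}Q_i\eta .
\end{equation}
The restriction to $|k|>1$ serves only to define this number. As in \cite{HS},
\begin{equation}\label{m1}
m=1+m_1\alpha+\cO(\alpha^{3/2}),\qquad m_1=\frac{8\pi}3\int_{\mathbb R^3}\frac{|\hat\varphi(k)|^2\,\dm^3k}{k^2(1+|k|/2)}.
\end{equation}

Let $K_\hy=\frac12p^2-|x|^{-1}+\frac12$, with ground state $\psi_\hy$. For a unit vector $\mathbf e$ put $d_1=\mathbf e\cdot x$ and $d_2=\frac12(3d_1^2-|x|^2)$, and define
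\begin{align*}
\beta_l(u)&=2\la d_l\psi_\hy,K_\hy(K_\hy^2+u^2)^{-1}d_l\psi_\hy\ra,\qquad l=1,2,\\
\beta_3(u)&=\la d_1\psi_\hy,(K_\hy^2+u^2)^{-1}|x|d_1\psi_\hy\ra .
\end{align*}
Let $E_*$ and $\psi_*$ be the ground state energy and ground state of $H_*=p^2/2m-V_\alpha$, and $K_*=H_*-E_*$. We define $\beta_*$ as $\beta_1$, with $K_*,\psi_*$ in place of $K_\hy,\psi_\hy$. Finally, with $s=uR$,
\begin{align*}
\hco(R)&=\frac1{\pi R^6}\int_0^\infty\dm u\,\ex^{-2s}\beta_1(u)^2P_1(s),\qquad
h_*(R)=\frac1{\pi R^6}\int_0^\infty\dm u\,\ex^{-2s}\beta_*(u)^2P_1(s),\\
h_2(R)&=\frac1{\pi R^6}\int_0^\infty\dm u\,\ex^{-2s}\beta_1(u)
\Big\{\frac{\beta_2(u)P_2(s)}{3R^2}+s^2(1+s)^2+\frac45u^2\beta_3(u)P_1(s)\Big\},
\end{align*}
where
\begin{align*}
P_1(s)&=3+6s+5s^2+2s^3+s^4,\\
P_2(s)&=45+90s+81s^2+42s^3+\tfrac{27}2s^4+3s^5+\tfrac12s^6 .
\end{align*}
$\hco$ is the crossover function of \cite{MS2}. It is bounded above and below by positive multiples of $R^{-6}(1+R)^{-1}$. Our main result is

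\begin{Thm}\label{Main}
There are $\alpha_0,L_0,C>0$ such that for all $0<\alpha\le\alpha_0$ and all $R\ge L_0/\alpha$
\begin{multline*}
\big|E_\alpha(R)-2E_{1,\alpha}+\alpha^8h_*(\alpha^2R)+\alpha^{10}h_2(\alpha^2R)\big|\\
\le C\big(\alpha^3\log\alpha^{-1}+(\alpha R)^{-3}\big)\,\alpha^8\hco(\alpha^2R).
\end{multline*}
\end{Thm}

The three terms of $h_2$ come from the electric quadrupole, from diamagnetism, and from the variation of the dipole wave over the atom. The first two have the form known from perturbation theory \cite{MBD,FS}.

By (\ref{Newton}), regular perturbation theory and scaling, $\beta_*(u)=m^{-3}\beta_1(u/m)+\cO(\alpha^2)$ uniformly in $u$. Also $|h_2(R)|\le C(1+R^{-2})\hco(R)$. Hence a simpler consequence of the theorem is
\[
E_\alpha(R)-2E_{1,\alpha}=-m\alpha^8\hco(m\alpha^2R)\big(1+\cO(\alpha^2+(\alpha R)^{-2})\big).
\]
To leading order this contains the predictions of \cite{MS2} for all $\gamma>1$. At distance $\alpha^{-2}R$ the term of order $\alpha^9$ is $-m_1\alpha^9(R\hco(R))'$. In view of \cite{BCVV} one expects a true correction of relative size $\alpha^3\log\alpha^{-1}$ in Theorem \ref{Main}, but we do not prove this.

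\section{Norm resolvent convergence}

We write $\|\Phi\|_s=\|(T^0+1)^{s/2}\Phi\|$ and $A_j^\pm=A^\pm(x_j+r_j)$. By scaling,
\begin{equation}\label{gint}
\int\dm k\,|g_k|^2|k|^{-s}=C_s\alpha^{2s-1},\qquad 0\le s<2.
\end{equation}
The standard bounds on creation and annihilation operators therefore give
\begin{equation}\label{Abd}
\|A_j^-\Phi\|\le C\alpha^{1/2}\|\Hf^{1/2}\Phi\|,\qquad
\|A_j^+\Phi\|\le C\alpha^{-1/2}\|\Phi\|+C\alpha^{1/2}\|\Hf^{1/2}\Phi\|.
\end{equation}
In particular
\begin{equation}\label{vbd}
\|v_j\Phi\|\le C\alpha^{-1/2}\|\Phi\|_1,\qquad\|v_j\Phi\|_{-1}\le C\|\Phi\|_1 .
\end{equation}
Decompose $T_n=T^0+B_0+B_1+B_2+B_2^*$ with
\[
B_0=\sum_jA_j^+\cdot A_j^-,\qquad B_1=-\sum_jp_j\cdot(A_j^++A_j^-),\qquad B_2=\tfrac12\sum_jA_j^+\cdot A_j^+ .
\]
Then
\begin{equation}\label{Bbd}
\begin{aligned}
\|B_0\Phi\|_{-1}&\le C\alpha\|\Phi\|_1,&\qquad \|B_1\Phi\|_{-1}&\le C\alpha^{1/2}\|\Phi\|_1,\\
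\|B_2\Phi\|_{-1}&\le C\|\Phi\|+C\alpha\|\Phi\|_1,& \|B_2^*\Phi\|&\le C\alpha\|\Phi\|_2 .
\end{aligned}
\end{equation}
It follows that, for a large fixed $z$,
\begin{equation}\label{equiv}
\tfrac12(T^0+1)\le T_n+W+z\le C(T^0+1).
\end{equation}

\noindent\textbf{Proof of Theorem \ref{ThmRes}}: In the first three steps $W=0$. Put $\sG_\omega=(T^0+z+\omega)^{-1}$ and $\sG=\sG_0$.

\step{1}{Photon pairs} We claim that
\begin{equation}\label{pairs}
\|(B_2^*\sG B_2-na_0)\Phi\|_{-1}\le C\alpha\|\Phi\|_1 .
\end{equation}
Bring $A_i^-\cdot A_i^-\,\sG\,A_j^+\cdot A_j^+$ into normal order, using $a(k)\sG_\omega=\sG_{\omega+|k|}a(k)$. By Cauchy--Schwarz and (\ref{gint}),
\[
\int\dm k_1\dm k_2\,|g_{k_1}||g_{k_2}|\,\|(\Hf+|k_1|+|k_2|)^{-1/2}a(k_1)a(k_2)\Phi\|\le C\alpha\|\Phi\|_1 .
\]
So the term without contraction is $\cO(\alpha^2)$ as a form with respect to $\|\cdot\|_1$. The same holds for the terms with one contraction. There the contraction contributes $\int\dm k|g_k|^2|k|^{-1}=C\alpha$, and each of the two remaining operators contributes $C\alpha^{1/2}$.

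With $\omega=|k_1|+|k_2|$ and $\xi=\alpha(k_1+k_2)$, the fully contracted part of $B_2^*\sG B_2$ is
\[
\frac12\sum_{i,j}\int\dm k_1\dm k_2\,|g_{k_1}\cdot g_{k_2}|^2\,\ex^{\im\xi\cdot(x_i+r_i)}\sG_\omega\,\ex^{-\im\xi\cdot(x_j+r_j)}.
\]
For $i=j$ the operator under the integral is $(T^0+z-p_j\cdot\xi+\frac12\xi^2+\omega)^{-1}$. It differs from $(\frac12\xi^2+\omega)^{-1}$ by at most $(T^0+z)\omega^{-2}+\alpha|p_j|\omega^{-1}$. Since $\omega^2\ge|k_1||k_2|$, the integrated difference is at most $C\alpha^2(T^0+z)+C\alpha|p_j|$. For $i\ne j$ the operator has norm at most $\omega^{-1}$ and shifts $p_j$ by $\xi$. As a form it is thus bounded by $C(\omega|\xi|)^{-1}$. After scaling, the integral is at most
\[
C\alpha\int\dm k_1\dm k_2\,|\hat\varphi(k_1)|^2|k_1|^{-3/2}|k_1+k_2|^{-1}|\hat\varphi(k_2)|^2|k_2|^{-3/2}.
\]
This is finite by the Hardy--Littlewood--Sobolev inequality, and (\ref{pairs}) follows.

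\step{2}{A corrector} For $\|f\|=1$ let $u=(T^0-na_0+z)^{-1}f$, $u_1=-\sG B_2u$, and $w=u+u_1$. By (\ref{Bbd}), $\|u_1\|\le C\alpha$ and $\|u_1\|_1\le C$. The residual is
\[
\rho=(T_n+z)w-f=B_1w+\big\{(na_0u+B_2^*u_1)+B_0w+B_2^*u+B_2u_1\big\}.
\]
The curly bracket is $\cO(\alpha)$ in $\|\cdot\|_{-1}$, and $\|\rho\|_{-1}\le C\alpha^{1/2}$. From
\begin{equation}\label{quad}
\la f,(T_n+z)^{-1}f\ra=\la f,w\ra-\la w,\rho\ra+\la\rho,(T_n+z)^{-1}\rho\ra
\end{equation}
we obtain $\la f,(T_n+z)^{-1}f\ra=\la f,u\ra-\la w,B_1w\ra+\cO(\alpha)$.

\step{3}{Parity} Let $\Pi=(-1)^N$, where $N$ counts the photons with $|k|>\alpha^{-1}$. For the part of $A^-_j$ with $|k|\le\alpha^{-1}$, the first bound in (\ref{Abd}) holds with $\alpha$ in place of $\alpha^{1/2}$. Hence
\[
\|(\Pi B_1\Pi+B_1)\Phi\|_{-1}\le C\alpha\|\Phi\|_1,\qquad
\|(\Pi B_2\Pi-B_2)\Phi\|_{-1}\le C\alpha^{1/2}\|\Phi\|_1 .
\]
Moreover $\|(\Pi-1)u\|_1\le2\alpha^{1/2}\|u\|_2$. Together these give $\|(\Pi-1)w\|_1\le C\alpha^{1/2}$. Therefore
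\[
\la w,B_1w\ra=\la\Pi w,B_1\Pi w\ra+\cO(\alpha)=-\la w,B_1w\ra+\cO(\alpha).
\]
The difference of the resolvents is self-adjoint, so the theorem holds for $W=0$.

\step{4}{The potential} Adding $W$ multiplies the difference of the resolvents by $1-(T_n+W+z)^{-1}W$ from the left and by $1-W(T^0+W-na_0+z)^{-1}$ from the right. Both factors are uniformly bounded, by (\ref{equiv}). \eop

\section{The bottom of the spectrum}

In this section $H=H_n+W$, where $W$ is a bounded potential and $\delta_0=\alpha+\|W\|_\infty$ is small. Let $E=\inf\mathrm{spec}\,H$ and $K=H-E$. We compare $K$ with $K^0=\sum_jK_{\hy,j}+\Hf$, whose ground state is $\psi_0=\psi_\hy^{\otimes n}\otimes\Omega$. By Section 3 and (\ref{Newton}),
\begin{equation}\label{close}
\|(K+1)^{-1}-(K^0+1)^{-1}\|\le C\delta_0,\qquad c(T^0+1)\le K+1\le C(T^0+1).
\end{equation}

We need exponential decay, as in \cite{Gr}, with uniform constants. Let $P_{\rm at}$ project onto $\psi_\hy^{\otimes n}$. Since $K^0\ge\frac38(1-P_{\rm at})$,
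\[
K\ge1-(K+1)^{-1}\ge\tfrac14(1-P_{\rm at})-C\delta_0 .
\]
Thus $K+U\ge\frac15$, where $U$ is the indicator function of a large fixed ball. For $F=c_0(1+|x|^2)^{1/2}$ with $c_0$ small this yields
\begin{equation}\label{Ag}
\mathrm{Re}\la\ex^{2F}\Phi,K\Phi\ra=\la\ex^F\Phi,(K-\tfrac12|\nabla F|^2)\ex^F\Phi\ra\ge c\|\ex^F\Phi\|_1^2-C\|\Phi\|^2 .
\end{equation}
As usual one first replaces $F$ by $F/(1+\nu F)$, and lets $\nu\to0$ in the consequences. For a small fixed $\lambda_0>0$ these are
\begin{align}
\|\ex^F\Phi\|_1&\le C\|\ex^F(K-z)\Phi\|_{-1}+C\|\Phi\|,\qquad\mathrm{Re}\,z\le4\lambda_0,\label{Ag1}\\
\|\ex^F\one(K\le4\lambda_0)\Phi\|_1&\le C\|\Phi\|,\label{Ag2}\\
\|\ex^F\ex^{-tK}\Phi\|^2&+\int_t^{t+1}\dm s\,\|\ex^F\ex^{-sK}\Phi\|_1^2\le C\|\ex^F\Phi\|^2,\qquad t\ge0.\label{Ag3}
\end{align}
For (\ref{Ag2}) note that the best constant $M$ satisfies $cM^2\le4\lambda_0M^2+C$. For (\ref{Ag3}) differentiate the first term. All three bounds also hold with $F/2$.

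For $|k|\le1$ define
\[
b(k)=a(k)-\im\sum_jg_k(r_j)\cdot x_j .
\]
These operators arise from $a(k)$ by conjugation with an $x$-dependent Weyl operator. One computes $b(k)K=(K+|k|)b(k)+J(k)$ with
\[
J(k)=\sum_j\Big(\im|k|\,g_k(r_j)\cdot x_j-\big(g_k(x_j+r_j)-g_k(r_j)\big)\cdot v_j\Big).
\]
This gives the pull-through formula and, with (\ref{vbd}), a bound on $J$:
\begin{gather}
b(k)(K-z)^{-1}=(K+|k|-z)^{-1}\big(b(k)-J(k)(K-z)^{-1}\big),\label{pull}\\
\|J(k)\Phi\|\le C\alpha^{3/2}|k|^{1/2}\|(1+|x|)\Phi\|_1 .\label{Jbd}
\end{gather}
We set
\[
\|\Phi\|_\sharp=\|\ex^{F/2}\Phi\|+\alpha^{-3/2}\operatorname*{ess\,sup}_{|k|\le1}|k|^{1/2}\|b(k)\Phi\| .
\]

\begin{Prop}\label{IR}
$K$ has a normalized ground state $\psi$ with
\begin{equation}\label{gs}
\|\psi-\psi_0\|\le C\delta_0,\qquad\|\ex^F\psi\|_1\le C,\qquad\|\ex^{F/2}b(k)\psi\|_1\le C\alpha^{3/2}|k|^{-1/2}.
\end{equation}
Let $\Phi^\perp=\Phi-\la\psi,\Phi\ra\psi$. If $\lambda_0$ is small enough, then for $0<\lambda\le\lambda_0$
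\begin{equation}\label{IRbd}
\|\one(K\le\lambda)\Phi^\perp\|\le C\alpha^{3/2}\lambda\|\Phi\|_\sharp .
\end{equation}
\end{Prop}

\pf
\step{1}{States of low energy} Let $\lambda\le2\lambda_0$ and let $\Phi$ be a unit vector in the range of $\one(K\le\lambda)$. For $2\lambda\le|k|\le1$ apply (\ref{pull}) to $\Phi$ and integrate over the circle $|z|=\frac34|k|$. The term containing $b(k)\Phi$ on the right is analytic inside the circle. So (\ref{Ag2}) and (\ref{Jbd}) give $\|b(k)\Phi\|\le C\alpha^{3/2}|k|^{-1/2}$.

Let $\Pi_b$ project onto the joint kernel of the $b(k)$, so that $1-\Pi_b\le\int_{|k|\le1}\dm k\,b(k)^*b(k)$. Let $\Theta$ be $P_{\rm at}$ times the projection onto states without photons of momentum $|k|>1$. Since $1-\Theta\le\one(K^0\ge\frac38)$, (\ref{close}) gives $\|(1-\Theta)\Phi\|\le C(\lambda+\delta_0)$. For fixed $x$, $\Pi_b$ projects the soft modes onto a coherent state of amplitude at most $C\alpha^{3/2}|x|$. Hence $\|\Theta\Pi_b-P_0\|\le C\alpha^{3/2}$, where $P_0$ projects onto $\psi_0$. Altogether
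\begin{equation}\label{star}
\|(1-P_0)\Phi\|\le\Big(\int_{|k|\le2\lambda}\dm k\,\|b(k)\Phi\|^2\Big)^{1/2}+C(\lambda+\delta_0).
\end{equation}

\step{2}{The ground state} We argue as in \cite{BFS}. Remove the photons with $|k|<k_0$ from the Fock space. As $k_0\to0$ the truncated interaction converges to the full one as a form, so the preceding estimates remain valid for small $k_0$. If $2\lambda<k_0$, the integral in (\ref{star}) is absent. The spectral subspace is then one-dimensional, and there is a ground state within $C\delta_0$ of $\psi_0$. A weak limit point as $k_0\to0$ is, after normalization, the required $\psi$. The remaining bounds in (\ref{gs}) follow from (\ref{Ag2}), from $(K+|k|)b(k)\psi=-J(k)\psi$, and from (\ref{Ag1}).

\step{3}{Spectral weight} Take $f\in C_c^\infty(-2,2)$ with $0\le f\le1$ and $f=1$ on $[0,1]$. Put $\Phi'=(f(K/\lambda)\Phi)^\perp$. Then $\|P_0\Phi'\|\le C\delta_0\|\Phi'\|$, and (\ref{star}) gives
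\[
\|\Phi'\|^2\le4\int_{|k|\le4\lambda}\dm k\,\|b(k)\Phi'\|^2 .
\]
By (\ref{Ag1}), $\|\ex^{F/2}(K-z)^{-1}\Phi\|_1\le C|\mathrm{Im}\,z|^{-1}\|\Phi\|_\sharp$ for $|z|\le4\lambda$. Inserting (\ref{pull}) into the Helffer--Sj\"ostrand formula we get
\[
\|b(k)f(K/\lambda)\Phi\|\le\|b(k)\Phi\|+C\alpha^{3/2}|k|^{1/2}\lambda^{-1}\|\Phi\|_\sharp .
\]
Together with (\ref{gs}) this shows $\|b(k)\Phi'\|\le C\alpha^{3/2}|k|^{-1/2}\|\Phi\|_\sharp$ for $|k|\le4\lambda$. Integration gives (\ref{IRbd}). \eop

By the spectral theorem, (\ref{IRbd}) implies
\begin{align}
\|\ex^{-tK}\Phi^\perp\|&\le C\alpha^{3/2}(1+t)^{-1}\|\Phi\|_\sharp+\ex^{-\lambda_0t}\|\Phi^\perp\|,\label{mix}\\
\|\one(K\le\lambda_0)K^{-1/2}\Phi^\perp\|&\le C\alpha^{3/2}\|\Phi\|_\sharp .\label{low}
\end{align}

\begin{lemm}\label{second}
Let $H=H_1$, and let $W$ be a potential with $\la\psi,W\psi\ra=0$ and $\|W\|_\infty\le c$. Then $K+W\ge-CM^2$, where $M=\sup\ex^{-F/2}|W|$.
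\end{lemm}

\pf Let $E',K',\psi'$ belong to $H_1+W$. Put $\Delta=\la\psi,K'\psi\ra=E-E'$ and $\Delta'=\la\psi',K\psi'\ra$. The eigenvalue equations give
\[
\Delta\la\psi,\psi'\ra=-\la W\psi,\psi'\ra,\qquad
\Delta'\la\psi,\psi'\ra=\big\la\psi,(W-\la\psi',W\psi'\ra)\psi'\big\ra .
\]
By (\ref{gs}), $|\la\psi,\psi'\ra|\ge\frac12$ and $\|W\psi\|_\sharp+\|W\psi'\|_\sharp\le CM$. Thus (\ref{low}), for $K$ and for $K'$, yields $\Delta\le CM\sqrt{\Delta'}$ and $\Delta'\le CM\sqrt\Delta$. Hence $\Delta\le CM^2$. \eop

For two atoms we set $\tilde H=H_2+\one(|x_1|,|x_2|\le L/4)V_{\alpha,L}$ and $\tilde E=\inf\mathrm{spec}\,\tilde H$. The added potential is $\cO(L^{-1})$, so Proposition \ref{IR} applies to $\tilde H$ for large $L$.

\begin{lemm}\label{cut}
For large $L$, $|\alpha^{-2}E_\alpha(R)-\tilde E|\le C\ex^{-cL}$.
\end{lemm}

\pf Cutting off the ground state of $\tilde H$ gives the upper bound on $E_\alpha(R)$.

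For the lower bound let $U$ be the indicator function of a large fixed neighbourhood of the configurations $(0,0)$ and $(r,-r)$. Away from them, either one electron is far from both nuclei or both electrons are near the same nucleus. The energies of H and H$^-$ exceed $-1$. By the IMS localization formula, the Schr\"odinger operator of the molecule plus $U$ is therefore at least $-1+c$ for large $L$. Theorem \ref{ThmRes} then gives $K_L+U\ge c/2$, where $K_L=H_2+V_{\alpha,L}-\alpha^{-2}E_\alpha(R)$. Hence (\ref{Ag2}) holds for $K_L$, with $F$ a small multiple of the distance to the two configurations.

Now take a state in an arbitrarily small spectral interval of $K_L$ at $0$. Localize it to the balls of radius $L/4$ around the two configurations and to the rest. The weight of the rest and the localization error are $\cO(\ex^{-cL})$. In each ball the hamiltonian is at least $\tilde E$, by the exchange symmetry. \eop

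\section{The dressed atom}

From now on $E,K,\psi$ refer to $H_1$, and
\[
\epsilon=(\alpha^3\log\alpha^{-1})^{1/2}.
\]
The proof of Theorem \ref{ThmRes} is unchanged if $g_k$ is restricted to $|k|>1$, which alters (\ref{a0}) by less than $C\alpha$. We decompose with respect to the total momentum. By continuity in $P$, the theorem and (\ref{equiv}) then hold for every $T_>(P)$. On $\mathfrak F_>$ the operator $D_0=\frac12\Pf^2+\Hf$ has a gap of at least $1$. Hence $E_>=-a_0+\cO(\alpha)$ is a simple eigenvalue with a gap of at least $\frac12$, and
\begin{equation}\label{fibre}
T_>(P)-E_>+|k|\ge c(\Hf+|k|)\qquad\text{for all $P$ and $|k|\ge1$.}
\end{equation}
The vector $\eta$ is invariant under $O(3)$, while $Q\eta$ and $\zeta$ transform as vectors. In particular they are orthogonal to $\eta$ and to $\Omega$. We choose $\la\Omega,\eta\ra>0$.

On Fock space let $|\xi|_\pm=\|(\Hf+1)^{\pm1/2}\xi\|$. From (\ref{Abd}) and $|\Pf|\le\alpha\Hf$ we have $|Q\xi|_-\le C\alpha^{1/2}|\xi|_+$. Therefore
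\begin{equation}\label{form}
\|(D_0+1)^{1/2}\eta\|\le C,\qquad\|(D_0+1)^{1/2}\zeta\|\le C\alpha^{1/2}.
\end{equation}

\begin{lemm}\label{Fock}
Equation (\ref{m1}) holds, and
\[
\|\eta-\Omega\|\le C\alpha,\qquad\|\zeta\|\le C\epsilon,\qquad
\big|Q_j\zeta_i-\tfrac12(1-m^{-1})\delta_{ij}\eta\big|_-\le C\epsilon .
\]
\end{lemm}

\pf With $\sR_k=(T_>(-\alpha k)-E_>+|k|)^{-1}$, the pull-through formulas read
\[
a(k)\eta=-\sR_k\,g_k\cdot Q\eta,\qquad
a(k)\zeta=\sR_k\big(g_k\eta+(Q+\alpha k)a(k)\eta-(g_k\cdot Q)\zeta\big).
\]
By (\ref{fibre}) and (\ref{form}),
\begin{align*}
\|(\Hf+|k|)^{1/2}a(k)\eta\|&\le C\alpha^{1/2}|g_k|,\\
\|(\Hf+|k|)^{1/2}a(k)\zeta\|&\le C|g_k|(|k|^{-1/2}+\alpha).
\end{align*}
Since $\int_{|k|>1}\dm k\,|g_k|^2|k|^{-2}\le C\epsilon^2$, the photon numbers of $\eta$ and $\zeta$ are $\cO(\alpha^2)$ and $\cO(\epsilon^2)$. This proves the first two bounds.

For $\xi\perp\Omega$ one has $|\xi|_-^2\le\int\dm k\,|k|^{-1}\|a(k)\xi\|^2$. Hence $|A_>^-\eta|_-\le C\alpha^{3/2}$, and $A^-_{>,j}\zeta_i$ equals $c_{ij}\Omega$ up to $\cO(\epsilon)$ in $|\cdot|_-$, with $|c_{ij}|\le C\alpha$. Also $|\Pf\zeta|_-+|A^+_>\zeta|_-\le C\epsilon$. So $|Q_j\zeta_i-c_{ij}\eta|_-\le C\epsilon$. Pairing with $\eta$ and using (\ref{mass}) identifies $c_{ij}$ up to $\cO(\epsilon)$.

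The same bounds give $|Q\eta-A_>^+\Omega|_-\le C\alpha$. For $\zeta^0=D_0^{-1}A_>^+\Omega$, (\ref{Bbd}) then shows
\[
\big\|(D_0+1)^{-1/2}\big((T_>(0)-E_>)\zeta^0-Q\eta\big)\big\|\le C\alpha .
\]
Thus $\la Q_i\eta,\zeta_i\ra=\la A^+_{>,i}\Omega,\zeta_i^0\ra+\cO(\alpha^{3/2})$, which is (\ref{m1}). \eop

For $w\in L^2(\mathbb R^3)$ and $\xi\in\mathfrak F_>$ we write $w\odot\xi=\ex^{-\im x\cdot\Pf}(w\otimes\xi)$, the modes $|k|\le1$ being empty. In the spirit of the trial states of \cite{HS,BCVV} we define
\[
\cI w=w\odot\eta,\qquad\cJ w=\cI w+\sum_ip_iw\odot\zeta_i .
\]
$\cI$ is an isometry and commutes with functions of $x$. Let $\sR=(K+1)^{-1}$, $\sR_*=(K_*+1)^{-1}$, and $\Delta=\sR\cI-\cI\sR_*$. We choose $\la\psi,\cI\psi_*\ra>0$.

\begin{Prop}\label{eff}
We have
\begin{gather*}
\|\Delta\|\le C\epsilon,\qquad\|\cI^*\Delta\|\le C\epsilon^2,\\
\|\ex^F(\psi-\cJ\psi_*)\|_1\le C\epsilon,\qquad\|\cI^*\psi-\psi_*\|\le C\epsilon^2 .
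\end{gather*}
\end{Prop}

\pf Let $h=\frac12p^2-V_\alpha$. Then
\begin{equation}\label{act}
H_1(w\odot\xi)=hw\odot\xi-\sum_jp_jw\odot Q_j\xi+w\odot T_>(0)\xi+\text{soft terms}.
\end{equation}
The soft terms contain one or two photons with $|k|\le1$. By (\ref{vbd}) their norm $\|\cdot\|_{-1}$ is at most $C\alpha^{3/2}\|w\odot\xi\|_1$. It follows that $(H_1-E_>)\cJ w=\cI H_*w+\rho$ with
\[
\rho=\sum_ihp_iw\odot\zeta_i-\sum_{i,j}p_ip_jw\odot\big(Q_j\zeta_i-\tfrac12(1-m^{-1})\delta_{ij}\eta\big)+\text{soft terms}.
\]
From $pw'\odot\zeta=p(w'\odot\zeta)+w'\odot\Pf\zeta$ we get $\|w'\odot\zeta\|_{-1}\le C\epsilon\|w'\|_{H^{-1}}$. All Fock vectors occurring in $\rho$ are orthogonal to $\eta$, and $\la\zeta_l,Q_j\zeta_i\ra=0$ by reflection symmetry. So Lemma \ref{Fock} gives
\begin{equation}\label{res}
\|\rho\|_{-1}\le C\epsilon\|w\|_{H^2},\qquad|\la\cJ w,\rho\ra|\le C\epsilon^2\|w\|_{H^2}^2 .
\end{equation}
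The first bound also holds with the weight $\ex^F$ on both sides. The vector $\cJ w-\cI w$ obeys the same bounds as $\rho$.

Take $w=\psi_*$, for which $\|\ex^F\psi_*\|_{H^2}\le C$. Pairing with $\psi$ gives $|E-E_>-E_*|\le C\epsilon$, and hence $\|\ex^FK\cJ\psi_*\|_{-1}\le C\epsilon$. This bounds $\one(K>\lambda_0)\cJ\psi_*$ by $C\epsilon$. As $\cJ\psi_*$ has no soft photons, $\|\cJ\psi_*\|_\sharp\le C$, and (\ref{IRbd}) bounds the rest of $(\cJ\psi_*)^\perp$. With (\ref{Ag1}) we obtain the third assertion. It implies $\la\cJ\psi_*,K\cJ\psi_*\ra=\cO(\epsilon^2)$, so that $E=E_>+E_*+\cO(\epsilon^2)$ by (\ref{res}).

Next take $w=\sR_*f$. Then $(K+1)\cJ w-\cI f$ satisfies (\ref{res}). This gives $\|\Delta\|\le C\epsilon$, and an identity of the form (\ref{quad}) gives $\|\cI^*\Delta\|\le C\epsilon^2$. Finally,
\[
(1-\sR_*)\cI^*\psi=\Delta^*\cI\psi_*+\Delta^*(\psi-\cI\psi_*)=\cO(\epsilon^2),
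\]
and $\la\psi_*,\cI^*\psi\ra=1+\cO(\epsilon^2)$. The last assertion follows from the spectral gap of $K_*$. \eop

We turn to the response functions. A \emph{density} is an operator $O=W(x)$. A \emph{current} is an operator $O=-\frac\im2(Y\cdot v+v\cdot Y)$. Here $W$ and the vector field $Y$ are real and smooth, and we put $Y=0$ for densities. Let $M$ be an upper bound for $\ex^{-F/2}|W|$, respectively $\ex^{-F/2}(|Y|+|\nabla Y|)$. Set $N=M$ for densities and $N=\alpha^{-1/2}M$ for currents. From (\ref{vbd}), (\ref{gs}), and $[b(k),v]=g_k-g_k(x)$,
\begin{equation}\label{Obd}
\|O\psi\|_{-1}\le CM,\qquad\|O\psi\|_\sharp\le CN .
\end{equation}
Define
\begin{align}
C_{OO'}(t)&=\la(O^*\psi)^\perp,\ex^{-tK}(O'\psi)^\perp\ra,\nonumber\\
\chi_{OO'}(u)&=\la\psi,Y\cdot Y'\psi\ra+\int_0^\infty\dm t\,\big(\ex^{\im ut}C_{OO'}(t)+\ex^{-\im ut}C_{O'O}(t)\big).\label{chi}
\end{align}
By (\ref{mix}), (\ref{low}) and (\ref{Obd}),
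\begin{equation}\label{chibd}
|C_{OO'}(t)|\le CNN'(1+t)^{-2},\qquad|\chi_{OO'}(u)|\le CMM' .
\end{equation}
We define $\chi^\hy$ by (\ref{chi}) with $K_\hy,\psi_\hy,p$ in place of $K,\psi,v$.

\begin{Prop}\label{resp}
Uniformly in $u\in\mathbb R$,
\[
|\chi_{d_1d_1}(u)-\beta_*(u)|\le C\epsilon^2,\qquad|\chi_{OO'}(u)-\chi^\hy_{OO'}(u)|\le C\alpha MM' .
\]
\end{Prop}

\pf For $|u|>1$ let $f(\lambda)=(\lambda+\im u)^{-1}$. For $|u|\le1$ multiply this by a smooth function which vanishes for $\lambda\le\lambda_0/2$ and equals $1$ for $\lambda\ge\lambda_0$. By (\ref{low}), replacing $(K+\im u)^{-1}$ by $f(K)$ changes $\chi$ by at most $C\alpha^3NN'$. For $K_*$ nothing changes, because of the gap. We claim that
\begin{equation}\label{fc}
\|f(K)\cI-\cI f(K_*)\|\le C\epsilon,\qquad
|\la\cI w,(f(K)\cI-\cI f(K_*))w\ra|\le C\epsilon^2\|w\|^2_{H^2}.
\end{equation}
By Duhamel's formula, $\ex^{\im t\sR}\cI-\cI\ex^{\im t\sR_*}$ has norm at most $C\epsilon|t|$. After multiplication by $\cI^*$ the norm is at most $C\epsilon^2(|t|+t^2)$. For $|u|\le1$, $f(K)$ is a uniformly smooth function of $\sR$, and Fourier transformation gives (\ref{fc}). For $|u|>1$ use
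\[
f(K)\cI-\cI f(K_*)=\big(1+(1-\im u)f(K)\big)\,\Delta\,(K_*+1)f(K_*).
\]
The outer factors are bounded, which gives the first bound. For the second, use the first to move $\cI^*$ through the left factor, and note that $\|(K_*+1)f(K_*)w\|\le C\|w\|_{H^2}/|u|$.

Let $\rho=\psi-\cI\psi_*$ and $w=d_1\psi_*$. Then $d_1\psi=\cI w+d_1\rho$ is orthogonal to $\psi$ by parity, and $\|d_1\rho\|\le C\epsilon$. The mixed terms in $\la d_1\psi,f(K)d_1\psi\ra$ have the form
\[
\la d_1\rho,f(K)\cI w\ra=\la\cI^*\rho,d_1f(K_*)w\ra+\cO(\epsilon^2)=\cO(\epsilon^2).
\]
Here $f(K_*)w=(K_*+\im u)^{-1}w$ decays exponentially, uniformly in $u$, by the analogue of (\ref{Ag1}). With (\ref{fc}) this proves the first assertion.

For the second let $M=M'=1$, and let $O_0$ be $O$ with $v$ replaced by $p$. We claim that
\[
O\psi=\cI O_0\psi_*+\xi,\qquad\|\xi\|_{-1}\le C\alpha^{1/2},\qquad\|\sR\xi\|\le C\alpha .
\]
For a density $\|\xi\|\le C\epsilon$. For a current, Proposition \ref{eff} and Lemma \ref{Fock} show that $\xi=\im\sum_iY_i\psi_*\odot Q_i\eta$, up to $\cO(\alpha)$ in $\|\cdot\|_{-1}$. This gives the first bound. By (\ref{act}), $(K+1)(Y_i\psi_*\odot\zeta_i)=Y_i\psi_*\odot Q_i\eta$ with the same accuracy, which gives the second.

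The claim persists when the ground state components are removed, since $\la\psi,\xi\ra=\la\psi,\sR\xi\ra$. As $|f(\lambda)|\le C(1+\lambda)^{-1}$, all terms containing $\xi$ or $\xi'$ are $\cO(\alpha)$. The remaining term is handled by (\ref{fc}). Passing from $K_*,\psi_*$ to $K_\hy,\psi_\hy$ costs $\cO(\alpha)$, by (\ref{Newton}) and (\ref{m1}). \eop

\section{The crossover function and its corrections}

\textbf{Proof of Theorem \ref{Main}}: Let $L$ be large and put
\[
\delta=\alpha+L^{-1},\qquad\ell=(\log L)^2,\qquad\tau\in\{L^3,2L^3\}.
\]
In atomic units the leading term $\alpha^6\hco(\alpha L)$ is of size $\delta^{-1}L^{-7}$. Errors $\cO(\delta^2L^{-7})$ are therefore admissible. By Lemma \ref{cut} it suffices to compute $\tilde E-2E$.

\step{1}{Closed paths} Let $\phi(f)=a(f)^*+a(f)$, and let
\[
(\mathsf j_tf)(u,k)=\ex^{\im ut}\Big(\frac{|k|}{\pi(k^2+u^2)}\Big)^{1/2}f(k),\qquad\text{so that}\quad\mathsf j_s^*\mathsf j_t=\ex^{-|t-s||k|}.
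\]
We use the Feynman--Kac formula of \cite{Hi}, in the version \cite[Theorem 1.1]{Ma}. For bounded $V$,
\begin{multline*}
\la\Phi,\ex^{-\tau(T_n+V)}\Phi\ra\\
=\ex^{n\tau\|g\|^2/2}\int\dm x\,\EE^x_{\rm W}\Big(\ex^{-\int_0^\tau V(q_t)\dm t}\big\la\Gamma(\mathsf j_\tau)\Phi(q_\tau),\ex^{\im\phi(\xi^0)}\Gamma(\mathsf j_0)\Phi(q_0)\big\ra\Big).
\end{multline*}
Here $\EE^x_{\rm W}$ is the Wiener expectation, $\Gamma$ denotes second quantization, and
\[
\xi^0=\sum_j\int_0^\tau\mathsf j_t\,g(r_j+q_t^j)\circ\dm q_t^j
\]
is a Stratonovich integral. Dirichlet conditions restrict the paths. A classical vector potential $Y$ adds the factor $\exp(\im\int Y\circ\dm q)$.

We extend each path by $q_t=(1+t)q_0$ on $[-1,0]$, by $q_t=(\tau+1-t)q_\tau$ on $[\tau,\tau+1]$, and by $0$ elsewhere. Each electron then starts and ends at its nucleus. Let $\xi_j$ be the integral of $\mathsf j_tg(r_j+q^j_t)\circ\dm q_t^j$ over the extended path. Let $\xi_j^-(q^j_0)$ be its part with $t\le0$. Put $f_j=\mathsf j_0^*\xi_j^-$ and $\upsilon_j=\xi_j^--\mathsf j_0f_j$. For one and two atoms we use the boundary states
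\[
\Psi=\psi_\hy\,\ex^{\im\phi(f_1)}\Omega,\qquad
\tilde\Psi=\ex^{-y(x)}\psi_\hy^{\otimes2}\,\ex^{\im\phi(f_1+f_2)}\Omega,
\]
where
\[
y(x)=\one(|x_1|,|x_2|<\ell)\Big(\la\upsilon_1(x_1),\upsilon_2(x_2)\ra+\int_0^1\dm s\,V_{\alpha,L}(sx)\Big).
\]
We have $|f_j(k)|\le|x_j||g_k|\min(1,|k|^{-1})$. Hence $\|\Psi\|_\sharp\le C$ and $\|\Psi-\psi\|\le C\alpha$.

The multiplier $|k|^{-1}(1-|\hat k\ra\la\hat k|)\ex^{-t|k|}$ is a symbol of order $-1$, uniformly in $t\ge0$. Its kernel is thus bounded by $C|x|^{-2}$. So the photon propagator between the two atoms is $\cO(\alpha L^{-2})$, and $|y|\le C\delta$. It follows that $\|\tilde\Psi\|_\sharp\le C$ and that $\tilde\Psi$ is within $C\delta$ of the ground state of $\tilde H$.

The vector $\upsilon_j$ is orthogonal to the range of every $\mathsf j_t$ with $t\ge0$, and likewise at the other end of the path. Carrying out the Gaussian integral, the field therefore contributes the positive weight
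\[
\exp\Big(-\tfrac12\Big\|\sum_j\xi_j\Big\|^2+\tfrac12\Big\|\sum_j\upsilon_j(q_0^j)\Big\|^2+\tfrac12\Big\|\sum_j\upsilon_j(q^j_\tau)\Big\|^2\Big).
\]
Let $\mathbb P_\tau$ be the normalized path measure of one atom. It is invariant under $O(3)$. Let $\EE$ be the expectation for two independent copies, each conditioned on $\sup_t|q_t|<\ell$. On this event, by the choice of $y$, the weight for two atoms is the product of the single atom weights and $\ex^{-S}$, where
\begin{equation}\label{S}
S=\int_{\mathbb R}\dm t\,V_{\alpha,L}(q_t^1,q_t^2)+\la\xi_1,\xi_2\ra .
\end{equation}

\step{2}{Finite time and bounded paths} Let $\Psi_t=\ex^{-tK}\Psi$. By (\ref{mix}),
\begin{equation}\label{perp}
\|\Psi_t^\perp\|\le\frac{C\alpha}{1+t},\qquad
\int_0^\tau\dm t\,\|\Psi_t^\perp\|_1\le C\alpha\log\tau .
\end{equation}
For the second bound use $\|\Psi_t^\perp\|_1\le C(1+t^{-1/2})\|\Psi_{t/2}^\perp\|$. In particular $Z=\la\Psi,\Psi_\tau\ra=|\la\psi,\Psi\ra|^2+\cO(\alpha^2\tau^{-2})$.

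Let $K^\ell\ge0$ be $K$ with Dirichlet conditions on $|x|<\ell$. Let $\theta$ be a smooth cutoff supported there and equal to $1$ on $|x|\le\ell/2$. Then $\Phi_t=\ex^{-tK^\ell}\one(|x|<\ell)\Psi-\theta\Psi_t$ solves $(\partial_t+K^\ell)\Phi_t=-[K,\theta]\Psi_t$. By (\ref{vbd}),
\[
\frac{\dm}{\dm t}\|\Phi_t\|^2\le\tau^{-1}\|\Phi_t\|^2+C\tau\ex^{-c\ell}\|\ex^F\Psi_t\|_1^2 .
\]
By (\ref{Ag3}), $\|\Phi_\tau\|\le C\tau\ex^{-c\ell}$. Hence $\mathbb P_\tau(\sup_t|q_t|\ge\ell)$ decays faster than any power of $L$.

The same argument applies to $\tilde H$ and $\tilde\Psi$, where (\ref{mix}) gives an error $\cO(\tau^{-2})$. Dividing the two functional integrals we find
\begin{equation}\label{logE}
\log\EE\,\ex^{-S}=-\tau(\tilde E-2E)+c_{\alpha,L}+\cO(L^{-6}),
\end{equation}
with $c_{\alpha,L}$ independent of $\tau$.

\step{3}{Multipole expansion} The charge and the current of a path at frequency $u$ are the distributions
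\[
\varrho(W)=\int\dm t\,\ex^{\im ut}\big(W(q_t)-W(0)\big),\qquad\jmath(Y)=\int\ex^{\im ut}Y(q_t)\circ\dm q_t .
\]
Almost surely they are of finite order and supported on the path. Since the path is closed,
\begin{equation}\label{cont}
\jmath(\nabla W)=-\im u\varrho(W).
\end{equation}
Write (\ref{S}) in Fourier variables and rescale $k$ by $\alpha$. The Coulomb term has the propagator $k^{-2}$. The second term has the propagator $\alpha^2(k^2+\alpha^2u^2)^{-1}$, acting on the transverse currents. By (\ref{cont}) the longitudinal currents can be expressed through $\varrho$. Since $k^{-2}-\alpha^2u^2k^{-2}(k^2+\alpha^2u^2)^{-1}=(k^2+\alpha^2u^2)^{-1}$,
\begin{equation}\label{Feyn}
S=\int\frac{\dm u}{2\pi}\int\dm x\,\dm x'\,G_u(r+x'-x)\big(\overline{\varrho^1(x)}\varrho^2(x')+\alpha^2\overline{\jmath^1(x)}\cdot\jmath^2(x')\big).
\end{equation}
Here $G_u=\varphi_\alpha*\varphi_\alpha*(|x|^{-1}\ex^{-\kappa|x|})$ with $\kappa=\alpha|u|$. By the mean value property, for $|x|>C\alpha$,
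\[
G_u(x)=\mathfrak f(u)\frac{\ex^{-\kappa|x|}}{|x|},\qquad
\mathfrak f(u)=\Big(\int\dm x\,\varphi_\alpha(x)\frac{\sinh\kappa|x|}{\kappa|x|}\Big)^2=1+\cO\big((\alpha\kappa)^2\ex^{C\alpha\kappa}\big).
\]

Expand $G_u(r+x'-x)$ in powers of $x$ and $x'$, and express the constant currents through dipoles by (\ref{cont}). The following \emph{multipoles} $\sigma$ occur, where $\nu\ne0$ is a multi-index. To each we assign an order $o$ and a weight $w_\sigma$:
\[
\begin{array}{lll}
\text{densities } W=x^\nu:&o=|\nu|-1,&w_\sigma=20^oL^{-o},\\[0.5ex]
\text{currents } Y=x^\nu\mathbf e_i:&o=|\nu|,&w_\sigma=20^o\alpha L^{1-o}.
\end{array}
\]
Let $X_\sigma$ be $W(q_t)\dm t$, respectively $Y(q_t)\circ\dm q_t$, and $X_\sigma(f)$ its integral against $f(t)$. Under $q\to-q$ it has parity $(-1)^{o+1}$. We obtain
\[
S=\sum_{\sigma,\sigma'}S_{\sigma\sigma'},\qquad S_{\sigma\sigma'}=X^1_\sigma(D_{\sigma\sigma'}X^2_{\sigma'}),
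\]
where the $D_{\sigma\sigma'}$ are convolution operators in time. For complex $x,x'$ with all components at most $L/20$ in modulus, the analytic continuation of $|r+x'-x|$ is within $L/5$ of $L$. By Cauchy's estimate the symbols satisfy
\begin{equation}\label{Dbd}
|D_{\sigma\sigma'}(u)|+(\alpha L)^{-1}|\partial_uD_{\sigma\sigma'}(u)|\le CL^{-3}w_\sigma w_{\sigma'}\ex^{-\alpha L|u|/2}.
\end{equation}
Consequently the kernels $\check D_{\sigma\sigma'}(t)$ obey
\begin{equation}\label{Dt}
\|\check D_{\sigma\sigma'}\|_{L^1}+\||t|^{1/2}\check D_{\sigma\sigma'}\|_{L^2}\le CL^{-3}w_\sigma w_{\sigma'}.
\end{equation}

The average of $S$ over the rotations of one path vanishes. For the first term of (\ref{S}) this is Newton's theorem, and for the second it holds because the averaged current is longitudinal. Both conditional expectations of $S$ are thus zero. So $\EE S=0$, and we may and do center every $X_\sigma$.

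We also multiply $W$ and $Y$ by a smooth radial cutoff, equal to $1$ on $|x|\le\ell$ and to $0$ on $|x|\ge2\ell$. This does not affect $\EE$. Let $\bar M_\sigma=(3\ell)^{o+1}$. In Section 5 we may take, up to a constant, $M_\sigma=1$ for $o\le2$ and $M_\sigma=\bar M_\sigma$ otherwise. Then
\begin{equation}\label{sum}
\sum_\sigma w_\sigma N_\sigma\le C .
\end{equation}

\step{4}{Higher moments} Let $f$ be a real step function on $[0,\tau]$. Inserting $\exp\int fW(q_t)\dm t$ or $\exp\int fY(q_t)\circ\dm q_t$ into the functional integral replaces $K$ by
\begin{equation}\label{Kf}
K-f(t)O-\tfrac12f(t)^2|Y|^2 ,
\end{equation}
with $O$ the density or current of Section 5. For currents this follows by analytic continuation in the classical vector potential. As in Davies' method \cite{Da}, we bound the propagator through the real part of (\ref{Kf}). For a current this is at least $-\frac12f^2\|Y\|_\infty^2$. For a density, centered with respect to $\psi$, it is at least $-Cf^2M_\sigma^2$ if $|f|\bar M_\sigma\le c$, by Lemma \ref{second}. The resulting exponential bounds extend to general $f$ by approximation. Adding the end pieces of the path and conditioning, we get for $p\ge2$
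\begin{equation}\label{mom}
\|X_\sigma(f)\|_{L^p(\EE)}\le
\begin{cases}
Cp\,(M_\sigma\|f\|_{L^2}+\bar M_\sigma\|f\|_{L^\infty})&\text{for densities},\\
C\sqrt p\,\bar M_\sigma\|f\|_{L^2}&\text{for currents}.
\end{cases}
\end{equation}

Apply (\ref{mom}) to $S_{\sigma\sigma'}$ with the second path fixed and $f=D_{\sigma\sigma'}X^2_{\sigma'}$. If exactly one multipole is a current, let it be $\sigma$. If $\sigma'$ is a density, (\ref{Dt}) gives
\[
\|f\|_{L^\infty}+\tau^{-1/2}\|f\|_{L^2}\le CL^{-3}w_\sigma w_{\sigma'}\bar M_{\sigma'}.
\]
If both are currents, use (\ref{Dbd}), Minkowski's inequality, and (\ref{mom}) for $X^2_{\sigma'}(\ex^{\im ut})$. The $L^p$ norm of $\|f\|_{L^2}$ then obeys the same bound with an extra factor $\sqrt p\,(\alpha L)^{-1/2}$. This is harmless because $\alpha^2(\alpha L)^{-1/2}\le\delta^2$.

Split $S=S_0+S_1+S_2$ according to whether $o+o'$ is $0$, $1$, or at least $2$. We have shown
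\[
\|S_j\|_{L^p}\le Cp\,L^{-3/2}\delta^j\ell^4,\qquad j=0,1,2.
\]
In particular $\EE\,\ex^{2|S|}\le C$. For $S_0$ we have $M_\sigma=1$, and $\EE|q_t|^8\le C$ by (\ref{Ag3}). So (\ref{mom}) also gives $\|S_0\|_{L^8}\le CL^{-3/2}$. Hence
\[
\EE(S^4\ex^{|S|})\le CL^{-6}(1+\delta\ell^4)^4\le C\delta^2L^{-4}.
\]
Reflecting one path at a time shows $\EE S_0^3=\EE S_0^2S_1=0$. Thus $|\EE S^3|\le CL^{-9/2}\delta^2\ell^{12}$. By Taylor's formula,
\begin{equation}\label{cum}
\log\EE\,\ex^{-S}=\tfrac12\EE S^2+\cO(\delta^2L^{-4}).
\end{equation}

\step{5}{The second moment} Let $\Gamma_{\sigma\sigma'}$ be the covariance operator of $X_\sigma$ and $X_{\sigma'}$ for one path. By independence,
\[
\EE S^2=\sum_{\sigma_1,\dots,\sigma_4}\mathrm{Tr}\big(D_{\sigma_1\sigma_2}^*\Gamma_{\sigma_1\sigma_3}D_{\sigma_3\sigma_4}\Gamma_{\sigma_4\sigma_2}\big).
\]
On $L^2(\mathbb R,\dm t)$ let $\sM$ be the Fourier multiplier $\ex^{-\alpha L|u|/4}$, and let $\sP$ be the projection onto $L^2[0,\tau]$. We view (\ref{chi}) as a Fourier multiplier and claim that, in trace norm,
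\begin{equation}\label{tr}
\|\sM(\Gamma_{\sigma\sigma'}-\sP\chi_{\sigma\sigma'}\sP)\sM\|_{\rm tr}\le CN_\sigma N_{\sigma'} .
\end{equation}

First consider $\mathbb P_\tau$ and times in $[0,\tau]$. The Dyson series for (\ref{Kf}) converges by (\ref{vbd}). It gives the mean $Z^{-1}\la\Psi_{\tau-t},O\Psi_t\ra$. For $t>s$ it gives the second moment kernel
\[
Z^{-1}\la O^*\Psi_{\tau-t},\ex^{-(t-s)K}O'\Psi_s\ra ,
\]
and on the diagonal there is the measure $Z^{-1}\la\Psi_{\tau-t},Y\cdot Y'\Psi_t\ra\dm t$. Covariances are not affected by constants, so we may assume $\la\psi,O\psi\ra=\la\psi,O'\psi\ra=0$.

Insert $\Psi_t=\la\psi,\Psi\ra\psi+\Psi_t^\perp$. The terms without $\Psi^\perp$ give the kernel of $\chi_{\sigma\sigma'}$, times $1+\cO(\alpha^2\tau^{-2})$. In the other terms we use (\ref{perp}) and
\[
\|O\Phi\|\le C\ell^3N_\sigma\|\Phi\|_1,\qquad\|\ex^{-tK}O\psi\|\le CN_\sigma(1+t)^{-1}.
\]
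So the covariance differs from the kernel of $\chi_{\sigma\sigma'}$ by a measure on $[0,\tau]^2$ of total variation at most $C\alpha\ell^7N_\sigma N_{\sigma'}$. A unit point mass between two factors $\sM$ has trace norm $C(\alpha L)^{-1}$. This part therefore contributes $C\ell^7L^{-1}N_\sigma N_{\sigma'}$ to (\ref{tr}).

Under $\mathbb P_\tau$ the $L^4$ norm of $\|\sM\sP X_\sigma\|_{L^2}$ is at most $C\ell^3N_\sigma\tau^{1/2}$, as in Step 4. By Step 2 and Cauchy--Schwarz, the conditioning is negligible in trace norm. By (\ref{chibd}), the part of $\sM\Gamma_{\sigma\sigma}\sM$ treated so far has operator norm at most $CN_\sigma^2$. On each end piece, $X_\sigma$ is a fixed bounded function of $t$ times a random number of variance at most $CM_\sigma^2$. The end pieces thus add an operator of rank at most $4$, whose norm is at most $CN_\sigma N_{\sigma'}$ by Cauchy--Schwarz. This proves (\ref{tr}).

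By (\ref{Dbd}), (\ref{sum}) and (\ref{tr}), replacing $\Gamma$ by $\sP\chi\sP$ changes $\EE S^2$ by $\cO(L^{-6})$. We then remove three of the four projections in the trace. Each removal produces a term with a factor $\sP B(1-\sP)B'\sP$, where $B,B'$ are products of the convolution operators. For these, $\|[\sP,B]\|_{\rm HS}^2\le2\int\dm t\,|t||\check B(t)|^2$. So (\ref{chibd}), (\ref{Dt}) and the Leibniz rule show that the error is again $\cO(L^{-6})$. The remaining trace is $\tau$ times the integral of the symbol.

Combine this with (\ref{logE}) and (\ref{cum}), and subtract the results for the two values of $\tau$. We arrive at
\begin{equation}\label{En}
\tilde E-2E=-\frac12\int\frac{\dm u}{2\pi}\sum_{\sigma_1,\dots,\sigma_4}\overline{D_{\sigma_1\sigma_2}}\,\chi_{\sigma_1\sigma_3}D_{\sigma_3\sigma_4}\chi_{\sigma_4\sigma_2}+\cO(\delta^2L^{-7}).
\end{equation}

\step{6}{Reduction to hydrogen} By parity, $\chi_{\sigma\sigma'}=0$ unless $o+o'$ is even. We sort the terms of (\ref{En}) by their total order $o_1+\dots+o_4$ and use (\ref{chibd}) and (\ref{Dbd}).

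Consider the terms of total order at least $4$. For those containing a current, the products $\prod_iw_{\sigma_i}M_{\sigma_i}$ sum to at most $C\alpha\delta^2$, and $\int\dm u\,\ex^{-\alpha L|u|}=2(\alpha L)^{-1}$. For those containing only densities the products sum to at most $CL^{-3}$, and $\|\chi_{\sigma\sigma'}\|_{L^2}\le CM_\sigma M_{\sigma'}$. Both groups are $\cO(\delta^2L^{-7})$.

In the finitely many remaining terms we remove the cutoff at $\ell$, by (\ref{chibd}) with $M=\cO(\ex^{-c\ell})$. We also replace $\mathfrak f$ by $1$, at the cost $\cO(\alpha L^{-9})$.

In the terms of total order $2$ we replace $\chi$ by $\chi^\hy$. By Proposition \ref{resp} the error is at most $CL^{-6}\delta^2\alpha(\alpha L)^{-1}$.

In the term of order $0$ the dipole response is a multiple of the unit matrix, and we replace it by $\beta_*$. Both functions are nonnegative and have bounded supremum and bounded integral. By Proposition \ref{resp} the error is at most $C\epsilon^2L^{-6}\min(1,(\alpha L)^{-1})$, which is $\cO(\epsilon^2)$ relative to the leading term.

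\step{7}{Evaluation} In every remaining term one of the two atoms carries two dipoles. Let it be the second, with dipole direction $\mathbf e$. By (\ref{cont}) and (\ref{Feyn}), the first atom then enters through $\im u^{-1}\jmath(\cE)$, where
\[
\cE(x)=\mathcal D(r-x)\mathbf e,\qquad\mathcal D(x)=(\kappa^2-\nabla\otimes\nabla)\frac{\ex^{-\kappa|x|}}{|x|}.
\]
Relation (\ref{cont}) may be used inside $\chi^\hy$, because the current of $\nabla W$ is $[K_\hy,W]$. The multipoles of order $o$ correspond to the Taylor term $\cE_o$ of degree $o$. We have $\mathrm{div}\,\cE=0$ and $\nabla^2\cE=\kappa^2\cE$. For divergence free fields, (\ref{chi}) reads
\[
\chi^\hy(Y,Y')=\la\psi_\hy,Y\cdot Y'\psi_\hy\ra-2\la Y\cdot\nabla\psi_\hy,K_\hy(K_\hy^2+u^2)^{-1}Y'\cdot\nabla\psi_\hy\ra .
\]

The linear field $\cE_1$ is the gradient of a harmonic quadratic polynomial plus $\frac12(\mathrm{curl}\,\cE(0))\wedge x$. The latter field is orthogonal to $\nabla\psi_\hy$. Let $\nabla^{\rm s}$ be the symmetrized gradient. By rotation invariance and $\la\psi_\hy,|x|^2\psi_\hy\ra=3$,
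\[
u^{-2}\chi^\hy(\cE_1,\cE_1)=\tfrac16\beta_2|\nabla^{\rm s}\cE(0)|^2+\tfrac12u^{-2}|\mathrm{curl}\,\cE(0)|^2 .
\]
Next, $\nabla\psi_\hy=-\hat x\psi_\hy=-K_\hy x\psi_\hy$. The part of $x\cdot\cE_2$ with angular momentum $1$ is $\frac1{10}\kappa^2|x|^2\cE_0\cdot x$, since $\nabla^2(x\cdot\cE_2)=\kappa^2\cE_0\cdot x$. After an integration by parts,
\[
u^{-2}\chi^\hy(\cE_0,\cE_2)=2\la\cE_0\cdot x\,\psi_\hy,(K_\hy^2+u^2)^{-1}\hat x\cdot\cE_2\,\psi_\hy\ra=\tfrac15\kappa^2\beta_3|\cE_0|^2 .
\]
Sum over $\mathbf e$, and in the terms of order $2$ over the two choices of the atom. The sum in (\ref{En}) becomes
\[
\beta_*^2|\mathcal D|^2+2\beta_1\Big(\tfrac16\beta_2|\nabla^{\rm s}\mathcal D|^2+\tfrac12u^{-2}|\mathrm{curl}\,\mathcal D|^2+\tfrac25\kappa^2\beta_3|\mathcal D|^2\Big),
\]
evaluated at $r$. Put $s=\kappa L$. The matrix $L^3\ex^s\mathcal D(r)$ has the eigenvalues $1+s+s^2$ (twice) and $-2(1+s)$. Also $\mathrm{curl}(\mathcal D\mathbf e)=\kappa^2\nabla(|x|^{-1}\ex^{-\kappa|x|})\wedge\mathbf e$. Hence
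\begin{align*}
|\mathcal D|^2&=2L^{-6}\ex^{-2s}P_1(s),\qquad|\mathrm{curl}\,\mathcal D|^2=2L^{-8}\ex^{-2s}s^4(1+s)^2,\\
|\nabla^{\rm s}\mathcal D|^2&=(\tfrac12\nabla^2-\kappa^2)|\mathcal D|^2-\tfrac12|\mathrm{curl}\,\mathcal D|^2=2L^{-8}\ex^{-2s}P_2(s).
\end{align*}
Inserting these expressions we conclude that
\[
\tilde E-2E=-\alpha^6h_*(\alpha L)-\alpha^8h_2(\alpha L)+\cO\big((\epsilon^2+\delta^3)\,\delta^{-1}L^{-7}\big).
\]
With Lemma \ref{cut} and $L=\alpha R$, multiplication by $\alpha^2$ gives Theorem \ref{Main}. \eop

\end{document}
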